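\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\fm}{\mathfrak m}\newcommand{\fc}{\mathfrak c}\newcommand{\fe}{\mathfrak e}
\newcommand{\fS}{\mathfrak S_1}\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
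\newcommand{\one}{\mathbf 1}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\spec}{spec}\DeclareMathOperator{\re}{Re}

\title{Non-perturbative reducibility for the Schr\"odinger equation\\ driven by two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on an interval, with Dirichlet boundary conditions and a smooth potential that is quasi-periodic in time with two frequencies. The potential is neither small nor fast oscillating. We prove that, for a generic potential, the equation is reducible for almost every frequency vector, so that all Sobolev norms stay bounded for all times. For an arbitrary potential we prove a dichotomy: for almost every frequency vector, either the equation is reducible, or its Floquet operator has an absolutely continuous component of finite even multiplicity. The second case does not occur for large frequencies. The proof uses trace class scattering theory in place of a KAM iteration.
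\end{abstract}

\section{Introduction}
This paper concerns the driven Schr\"odinger equation
\begin{equation}\label{eq}
i\partial_t\psi=-\partial_{xx}\psi+V(\omega t,x)\psi,\qquad x\in[0,\pi],\qquad \psi(t,0)=\psi(t,\pi)=0,
\end{equation}
where $V:\T^2\times[0,\pi]\to\R$ is smooth, $\T=\R/2\pi\Z$ and $\omega\in\R^2$. There is no small parameter. We ask whether a quasi-periodic change of variables makes \eqref{eq} diagonal and autonomous. We show that, up to a null set of frequencies, there is a single integer obstruction, and that it vanishes for generic $V$.

KAM theory gives reducibility of such equations for small drivings, see for instance \cite{BG,EK}. Franzoi and Maspero \cite{FM} replaced smallness by the condition $|\omega|\gg1$, for the Klein--Gordon equation and a set of frequencies of large relative measure. They left two questions open. The first is the fast driven Schr\"odinger equation. It was treated in \cite{Su} for smoothing drivings, and the case of a potential is recorded as open in \cite{Fr}. The second is reducibility when the driving is neither small nor fast. In that regime the available results for quasi-periodic potentials are upper bounds on Sobolev norms: a power of $\log t$ in the analytic case \cite{Bo,Wa}, and $t^\epsilon$ in the smooth case, see \cite{BGMR}. For two frequencies, we answer the first question for all potentials and the second for generic ones. We know of no earlier reducibility theorem for a PDE with a quasi-periodic potential in which both the size and the frequencies are unrestricted.

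Global results do exist in finite dimension, for cocycles over a circle rotation. These are the return maps of flows with two frequencies. Avila and Krikorian \cite{AK} proved an almost sure dichotomy between reducibility and non-uniform hyperbolicity for Schr\"odinger cocycles. In compact groups, reducible cocycles are dense over recurrent Diophantine rotations, and there is a quantized obstruction called the degree \cite{Kr,Fra,Ka,HPZ}. The degree is related to absolutely continuous spectrum \cite{Fra,Ti}. The density theorems rest on renormalization followed by a finite dimensional KAM scheme. We use neither.

In physics the obstruction is known as topological frequency conversion: the system transfers energy from one drive to the other at a quantized rate \cite{MRH}. For systems with finitely many levels, Crowley, Martin and Chandran \cite{CMC} argued that this behaviour requires fine tuning; see also \cite{YB}. Theorem \ref{thm2}(iii) proves a statement of this kind for \eqref{eq}.

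\subsection{Main result}
Our only assumption is the following.
\begin{itemize}
\item[\textbf{(V)}] $V$ is real, and its even extension in $x$ belongs to $C^\infty(\T^2\times\T)$.
\end{itemize}
Let $\cV$ be the Fr\'echet space of these potentials. Put $\cH=L^2(0,\pi)$ and $e_j=\sqrt{2/\pi}\sin jx$. Let $H_0=\diag(j^2)_{j\geq1}$ be the Dirichlet Laplacian and let $\cH^r$ be the domain of $H_0^{r/2}$. Denote by $U_t(\theta)$ the propagator of $H_0+V(\theta+\omega t)$ from time $0$ to time $t$.

We call \eqref{eq} \emph{reducible} if there are unitary operators $\cT(\theta)$ on $\cH$, with $\cT^{\pm1}\in C^\infty(\T^2;\cL(\cH^r))$ for all $r\ge0$, and real numbers $\lambda_j=j^2+O(1)$, such that
\begin{equation}\label{floq}
U_t(\theta)=\cT(\theta+\omega t)\,e^{-it\diag(\lambda_j)}\,\cT(\theta)^{-1}\qquad\text{for all }t,\theta .
\end{equation}

\begin{thm}\label{thm1}
There is a dense $G_\delta$ set of potentials $V\in\cV$ for which \eqref{eq} is reducible for Lebesgue almost every $\omega\in\R^2$.
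\end{thm}

To describe what happens for an arbitrary potential, consider the Floquet operator
\[
K=K_0+V,\qquad K_0=-i\omega\cdot\partial_\theta+H_0,\qquad\text{on }L^2(\T^2;\cH).
\]
It has pure point spectrum when \eqref{eq} is reducible. We call $\omega$ Diophantine, with exponent $\tau\geq1$, if $|\omega\cdot\ell|\ge\gamma|\ell|^{-\tau}$ for some $\gamma>0$ and all $\ell\in\Z^2\setminus\{0\}$.

\begin{thm}\label{thm2}
\begin{itemize}
\item[(i)] For $V\in\cV$ and Diophantine $\omega$, the absolutely continuous part of $K$ has constant multiplicity $\fm(V,\omega)\in\{0,2,4,\dots\}$ on $\R$. The function $\fm$ is upper semicontinuous. With an absolute constant $C_0$,
\[
\fm(V,\omega)\le C_0|\omega|^{-1}\|V\|_{C^6}(1+\|V\|_{C^6})^2 .
\]
\item[(ii)] For every $V\in\cV$ and almost every $\omega$, equation \eqref{eq} is reducible if and only if $\fm(V,\omega)=0$.
\item[(iii)] For every Diophantine $\omega$, the set $\{V:\fm(V,\omega)=0\}$ is open and dense in $\cV$.
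\end{itemize}
\end{thm}

Parts (i) and (ii) settle the fast driven case, on a set of full measure.

\begin{cor}\label{cor1}
For every $V\in\cV$, equation \eqref{eq} is reducible for almost every $\omega$ with $|\omega|>C_0\|V\|_{C^6}(1+\|V\|_{C^6})^2$.
\end{cor}

Formula \eqref{floq} has the usual dynamical consequence.

\begin{cor}
For the pairs $(V,\omega)$ of Theorem \ref{thm1} and Corollary \ref{cor1}, and for every $r\geq0$, each solution with $\psi(0)\in\cH^r$ is almost periodic in $\cH^r$. Moreover
\[
C_r^{-1}\|\psi(0)\|_{\cH^r}\le\|\psi(t)\|_{\cH^r}\le C_r\|\psi(0)\|_{\cH^r}\qquad\text{for all }t\in\R .
\]
\end{cor}

\begin{rem}
One should not expect (ii) to hold for every Diophantine $\omega$. Non-reducible systems arbitrarily close to constants exist already in finite dimension \cite{El}.
\end{rem}

\subsection{Scheme of the proof}
The return map to $\{\theta_1=0\}$ is a unitary operator $\cU$ on $L^2(\T;\cH)=\ell^2(\Z;\cH)$. We regard it as the evolution along a wire whose sites are the Fourier modes of $\theta_2$.

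\paragraph{Normal forms.} In Section \ref{sec:nf} a variant of the Magnus normal form of \cite{FM} makes the driving trace class, uniformly in $\omega$. The current through a section of the wire is then a trace class operator.

\paragraph{Currents.} In Section \ref{sec:ac} we show that $\fm$ is the largest stationary current that the wire can carry. By duality it is also an infimum of trace norms.

\paragraph{Slow transport and reducibility.} If $\fm=0$, exponential weights change $\cU$ very little in trace norm. Jensen's formula then produces almost opaque stretches of the wire (Section \ref{sec:tr}). This combines the weights of \cite{CT} with the complexification of the angle used in \cite{He,Av}. In Section \ref{sec:red} we exclude double resonances by varying $\omega$, in the spirit of \cite{BoG}, and obtain reducibility.

\paragraph{Removing the obstruction.} In Section \ref{sec:gen} a small random perturbation couples the wire to one very high mode $e_N$, much like B\"uttiker's probe \cite{Bu}. In a narrow window of energies this mode acts as a reflecting impurity. Spectral averaging, an idea taken from random operators \cite{SW}, shows that the expected value of $\fm$ drops. Semicontinuity and Baire's theorem conclude the proof, as in \cite{AD}.

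\section{Functional settings}
Scalar products are linear in the second argument. Haar measures on tori, and $dz$ on the unit circle, have mass one. The trace class is $\fS$, with norm $\|\cdot\|_1$. A quantity is $O(N^{-\infty})$ if it is $O(N^{-p})$ for every $p$. Constants may depend on $V$ and $\omega$ unless we say otherwise.

For Diophantine $\omega$, multiplication by a smooth phase $e^{ig(\theta)}$ replaces the $x$-average of $V$ by a constant. We therefore work in the subspace $\cV_0\subset\cV$ of potentials with zero $x$-average. After reflecting and permuting the angles, we assume $\omega_1>0$.

\paragraph{Matrix classes.} We write $X\in\cA^m$ if the entries of $X(\theta)$ in the basis $(e_j)$ satisfy
\[
|\partial_\theta^aX_{jk}|\le C_{a,p}(j+k)^m\la j-k\ra^{-p}\qquad\text{for all }a,p .
\]
Then $\cA^m\cA^{m'}\subset\cA^{m+m'}$, $[H_0,\cA^m]\subset\cA^{m+1}$ and $\cA^0\subset C^\infty(\T^2;\cL(\cH^r))$. The norms $\sum_h\la h\ra^p\sup_j\|X_{j,j+h}\|_{C^a}$ are submultiplicative up to constants, so $\cA^0$ is closed under exponentials. If $V=\sum_hv_h(\theta)e^{ihx}\in\cV_0$, then $V_{jk}=v_{j-k}-v_{j+k}$. Hence $V\in\cA^0$, and its diagonal is in $\cA^{-\infty}$.

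\paragraph{The return operator.} By the Dyson series, $U_t(\theta)$ is smooth in $\theta$ with values in $\cL(\cH^r)$, locally uniformly in $t$. One has
\[
U_{t+t'}(\theta)=U_t(\theta+\omega t')U_{t'}(\theta),\qquad (e^{-itK}\Psi)(\theta+\omega t)=U_t(\theta)\Psi(\theta).
\]
Put $T=2\pi/\omega_1$, $\alpha=\omega_2T$ and $A(\varphi)=U_T(0,\varphi)$. On $\cK=L^2(\T;\cH)$ define
\[
\cU=SA,\qquad (Sf)(\varphi)=f(\varphi-\alpha).
\]
The map $\Psi\mapsto f_t(\varphi)=U_t(0,\varphi)^{-1}\Psi(\omega_1t,\varphi+\omega_2t)$ turns $K$ into $-i\partial_t$ with the boundary condition $f_{t+T}=\cU^{-1}f_t$. So the absolutely continuous multiplicity of $K$ at $\sigma$ is that of $\cU$ at $e^{-i\sigma T}$.

A \emph{gauge} is a smooth family of unitaries $\cT(\theta)$. It replaces $K$ by $\cT^*K\cT$ and $U_t(\theta)$ by $\cT(\theta+\omega t)^*U_t(\theta)\cT(\theta)$. We keep the notation $U_t,A,\cU$ in every gauge.

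Let $n=-i\partial_\varphi$, let $\Pi_k$ be the projection on $n\ge k$, and let $\Theta$ be multiplication by $e^{i\varphi}$. Then
\begin{equation}\label{cov}
\Theta\,\cU\,\Theta^{-1}=e^{i\alpha}\cU,\qquad \Theta\,\Pi_k\Theta^{-1}=\Pi_{k+1}.
\end{equation}

\section{Normal forms}\label{sec:nf}
Fix a real function $\varrho\in C_c^\infty(-t_*,t_*)$ with integral one.

\begin{lem}[Trace class normal form]\label{magnus}
For $V\in\cV_0$ and any $\omega\in\R^2$ there is a self-adjoint $X\in\cA^0$ such that $e^{iX}Ke^{-iX}=K_0+R$ with $R\in C^\infty(\T^2;\fS)$. Moreover:
\begin{itemize}
\item[(i)] $\|R\|_{C^1(\T^2;\fS)}\le C_\varrho\|V\|_{C^6}(1+\|V\|_{C^6})^2$, with $C_\varrho$ independent of $V,\omega$. In this norm $R$ is continuous in $(V,\omega)\in C^6\times\R^2$.
\item[(ii)] $X(\theta)$ depends only on $V(\theta+\omega t)$ for $|t|\le t_*$.
\item[(iii)] $R$ extends holomorphically to complex $V$, and is bounded in $C^3(\T^2;\fS)$ on bounded subsets of $C^8$.
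\end{itemize}
\end{lem}

\begin{proof}
Let $V_t(\theta)=e^{itH_0}V(\theta+\omega t)e^{-itH_0}$, so that $\partial_tV_t=i[K_0,V_t]$. Put
\[
X=\int\Big(\int_{-\infty}^t\varrho-\one_{t>0}\Big)V_t\,dt,\qquad V^\varrho=\int\varrho(t)V_t\,dt .
\]
Integration by parts gives $i[X,K_0]=V^\varrho-V$. Therefore
\[
R=\int_0^1e^{isX}\big(V^\varrho+is[X,V]\big)e^{-isX}\,ds .
\]
Identify $\cH$ with the odd functions in $L^2(\T)$, and write $V=\sum_{\ell,\,h\ne0}v_{\ell,h}e^{i\ell\cdot\theta+ihx}$. Put $D_x=-i\partial_x$, $\hat\varrho(u)=\int\varrho e^{iut}dt$ and $\beta(u)=(1-\hat\varrho(u))/(iu)$. Then
\[
X=\sum v_{\ell,h}\,e^{i\ell\cdot\theta+ihx}\beta(\omega\cdot\ell+h^2+2hD_x),
\]
and $V^\varrho$ is the same sum with $\hat\varrho$ in place of $\beta$. The function $\beta$ is bounded and $\beta'\in L^1$. Uniformly in $c\in\R$ and $h\neq0$,
\[
\|\hat\varrho(c+2hD_x)\|_1\le C,\qquad
\big\|[\beta(c+2hD_x),e^{ih'x}]\big\|_1=\sum_{j\in\Z}|\beta(c+2h(j+h'))-\beta(c+2hj)|\le|h'|\,\|\beta'\|_{L^1}.
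\]
Both operators are continuous in $c$ in trace norm. Since $\sum|h||v_{\ell,h}|\le C\|V\|_{C^5}$, we get
\[
\|X\|+\|V^\varrho\|_1\le C\|V\|_{C^5},\qquad \|[X,V]\|_1\le C\|V\|^2_{C^5}.
\]
These expressions are linear or bilinear in $V$. The same bounds therefore apply to $\theta$-derivatives, to differences and to complex $V$, and all the claims follow.
\end{proof}

The second normal form is standard for operators with growing gaps \cite{Ho,BGMR}. Its proof is recalled in Appendix \ref{app}.

\begin{lem}[Smoothing normal form]\label{smooth}
For $V\in\cV_0$ and Diophantine $\omega$ there is a gauge $\cT_0\in1+\cA^{-1}$ such that
\[
\cT_0^*K\cT_0=-i\omega\cdot\partial_\theta+D+R,\qquad D=\diag(\mu_j),\quad \mu_j=j^2+O(1/j),\quad R\in\cA^{-\infty}.
\]
\end{lem}

In both gauges, Duhamel's formula shows that $A$ is \emph{admissible}. By this we mean that $A$ is unitary and $A-A_0\in C^\infty(\T;\fS)$ for a constant diagonal unitary $A_0$. It also gives
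\begin{equation}\label{F}
F(\varphi):=-iA^*\partial_\varphi A=-\int_0^TU_t(0,\varphi)^*\,\partial_{\theta_2}R(\omega_1t,\varphi+\omega_2t)\,U_t(0,\varphi)\,dt .
\end{equation}

\section{Currents and absolutely continuous spectrum}\label{sec:ac}
In this section $A$ is admissible and $\alpha/2\pi$ is irrational. The $m$-th Fourier coefficient of $A$ occurs in $|m|$ blocks of $[\Pi_k,A]$. Hence
\begin{equation}\label{comm}
\|[\Pi_k,\cU]\|_1\le C\|A-A_0\|_{C^3(\T;\fS)} .
\end{equation}
Let $\cW$ be a unitary operator with $\cW-\cU\in\fS$. Its \emph{current} is
\[
I_k=\cW^*\Pi_k\cW-\Pi_k=\cW^*[\Pi_k,\cW]\in\fS .
\]

We use Pearson's theorem \cite[Ch.~6]{Ya}. If $\cW_1,\cW_2$ are unitary, $J$ is bounded and $\cW_2J-J\cW_1\in\fS$, then $\cW_2^{-t}J\cW_1^tP_\ac(\cW_1)$ converges strongly as $t\to\pm\infty$. The limits intertwine the two operators and take values in the absolutely continuous subspace of $\cW_2$. Thus
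\[
P_\pm=\operatorname*{s-lim}_{t\to\pm\infty}\cW^{-t}\Pi_k\cW^tP_\ac(\cW)
\]
exist, and they are orthogonal projections commuting with $\cW$. They do not depend on $k$: apply the theorem with $J=\Pi_k-\Pi_{k+1}$ and $\cW_2=SA_0$, which has pure point spectrum.

Diagonalize $\cW$ on $\int^\oplus\cK(z)\,d\nu(z)$, where $d\nu=dz+d\nu_s$ and $\nu_s$ is singular. The next lemma is a form of the Landauer--B\"uttiker formula; compare \cite{AJPP}.

\begin{lem}\label{LB}
If $\rho$ is bounded and commutes with $\cW$, then
\[
\tr(\rho I_k)=\int\tr\big[\rho(z)(P_+(z)-P_-(z))\big]\,dz .
\]
\end{lem}

\begin{proof}
Write $I_k=\sum_a\lambda_a|u_a\ra\la u_a|$ with $\|u_a\|=1$ and $\sum|\lambda_a|<\infty$. Put $I(z)=\sum_a\lambda_a|u_a(z)\ra\la u_a(z)|$. Then $\tr(\rho I_k)=\int\tr(\rho(z)I(z))\,d\nu$.

Let $f,g$ be absolutely continuous vectors with bounded fibres. Parseval's identity and telescoping give
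\[
\int\la f(z),I(z)g(z)\ra\,dz=\sum_{t\in\Z}\la\cW^tf,I_k\cW^tg\ra=\la f,(P_+-P_-)g\ra .
\]
Hence $I(z)=P_+(z)-P_-(z)$ for Lebesgue almost every $z$.

Now let $f,g$ be arbitrary, and let $E$ be the spectral projection of an arc $\Delta$ centred at $z$. Since $\|(\cW-z)E\|\le C|\Delta|$, we have $|\la Ef,I_kEg\ra|\le C|\Delta|\,\|Ef\|\,\|Eg\|$. Divide by $\nu(\Delta)^2$ and shrink $\Delta$. By Lebesgue differentiation for the $\ell^2$-valued functions $(|\lambda_a|^{1/2}\la u_a(z),f(z)\ra)_a$, the left side tends to $|\la f(z),I(z)g(z)\ra|$ for $\nu$-almost every $z$. For $\nu_s$-almost every $z$ the right side tends to zero, because $|\Delta|/\nu(\Delta)\to0$. So $I(z)=0$ for $\nu_s$-almost every $z$.
\end{proof}

Define the \emph{capacity}
\[
\fc(\cW)=\sup\{\tr(\rho I_k):\ \rho=\rho^*,\ \|\rho\|\le1,\ [\rho,\cW]=0\}.
\]
It is finite. By Lemma \ref{LB} it is independent of $k$, and
\begin{equation}\label{cap}
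\fc(\cW)\le\int\|P_+(z)-P_-(z)\|_1\,dz\le\int\dim\cK(z)\,dz .
\end{equation}
Since $(P_+-P_-)^2+(P_++P_--P_\ac)^2=P_\ac$, equality throughout \eqref{cap} forces $P_++P_-=P_\ac$, and hence $P_+P_-=0$.

\begin{prop}\label{mult}
The absolutely continuous part of $\cU$ has a constant finite multiplicity $\fm$. For $\cW=\cU$ the projections $P_\pm(z)$ have constant ranks, and $P_++P_-=P_\ac$. Moreover
\begin{gather}
\tr\big((P_+-P_-)g(\cU)I_k\big)=\fm\int g(z)\,dz\qquad\text{for bounded Borel }g,\label{flux}\\
\fm=\inf_B\int_\T\big\|F+A^*B(\cdot+\alpha)A-B\big\|_1\,d\varphi .\label{dual}
\end{gather}
Here $B$ runs over the self-adjoint trigonometric polynomials with finitely many non-zero matrix entries.
\end{prop}

\begin{proof}
By \eqref{cov}, $P_\pm$ and $P_\ac$ commute with $\Theta$. So they are multiplication operators in $\varphi$. Also, the ranks $m_+$ of $P_+(z)$ and $m_-$ of $1-P_+(z)$ are invariant under $z\mapsto e^{i\alpha}z$, hence constant almost everywhere. Put $\fm=m_++m_-$.

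Let $m\le m_+$ be finite. Choose $f_1,\dots,f_m$ in the range of $P_+$ with orthonormal fibres. The vectors $\cU^tf_a$ are then orthonormal. Let $Q$ be the projection on the span of those with $t\ge0$. By telescoping,
\[
\tr(\Theta^{-k}Q\Theta^kI_0)=\tr(QI_k)=\sum_a\big(1-\|\Pi_kf_a\|^2\big)\longrightarrow m\qquad(k\to+\infty).
\]
The commutator $[Q,\cU]$ has finite rank and $\Theta^k\to0$ weakly. So a weak limit point $\rho_+$ of $\Theta^{-k}Q\Theta^k$ commutes with $\cU$. It satisfies $0\le\rho_+\le1$ and $\tr(\rho_+I_0)=m$.

The same construction in the range of $P_\ac-P_+$, with $k\to-\infty$, gives $0\le\rho_-\le1$ with $\tr(\rho_-I_0)=-m'$, for any finite $m'\le m_-$. Testing with $\rho_+-\rho_-$ shows that $\fc(\cU)\ge\fm$. Hence $\fm$ is finite and equality holds in \eqref{cap}. This gives $P_++P_-=P_\ac$, and \eqref{flux} follows from Lemma \ref{LB}.

For a bounded multiplication operator $\rho$, expansion in Fourier series gives
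\begin{equation}\label{trF}
\tr(\rho I_0)=\tr(\rho A^*[\Pi_0,A])=\sum_{m\in\Z} m\tr\big(\widehat{\rho A^*}(-m)\hat A(m)\big)=\int\tr(\rho F)\,d\varphi .
\end{equation}
By the Hahn--Banach theorem in $L^1(\T;\fS)$, the infimum in \eqref{dual} is the supremum of \eqref{trF} over the self-adjoint contractions $\rho(\varphi)$ with $A\rho A^*=\rho(\cdot+\alpha)$. This condition means $[\rho,\cU]=0$. The supremum is at most $\fc(\cU)=\fm$, and $P_+-P_-$ attains this value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
By Lemma \ref{LB}, \eqref{trF} and \eqref{F}, in either gauge of Section \ref{sec:nf} we have
\[
m_+-m_-=\tr I_0=\int\tr F\,d\varphi=0 .
\]
So $\fm=2m_+$. Now use the gauge of Lemma \ref{magnus} with a fixed $\varrho$, and let $\omega_1$ be the largest component of $\omega$. Taking $B=0$ in \eqref{dual} gives $\fm\le T\|R\|_{C^1(\T^2;\fS)}$, which is the stated bound.

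The propagators and their adjoints are strongly continuous in $(V,\omega)$. So for each $B$ the integral in \eqref{dual} is continuous in $(V,\omega)\in C^6\times\{\omega_1>0\}$. The infimum is therefore upper semicontinuous.
\end{proof}

We next show that a suitable impurity lowers the capacity. For a unit vector $v\in\cK$ put
\[
\cU_v=\cU\,(1-2|v\ra\la v|).
\]

\begin{lem}\label{reflect}
Assume $m_+=m_->0$. Let $\cK_\R$ be a closed real subspace with $\cK_\R+i\cK_\R=\cK$. Then every dense subset of the unit sphere of $\cK_\R$ contains a vector $v$ with $\fc(\cU_v)<\fm$.
\end{lem}

\begin{proof}
The wave operators $\Omega_\pm=\operatorname{s-lim}\,\cU_v^{-t}\cU^tP_\ac$ exist and are complete. The asymptotic projections of $\cU_v$ are $\Omega_\pm P_\pm\Omega_\pm^*$. By \eqref{cap} we have $\fc(\cU_v)\le\fm$, and equality implies $P_+\Omega_+^*\Omega_-P_-=0$.

The cyclic subspace of $v$ reduces both $\cU$ and $\cU_v$, and they agree on its complement. So the fibre of $\Omega_+^*\Omega_-$ at $z$ is the identity on $v(z)^\perp$ and multiplies $v(z)$ by a number $\sigma(z)$. By the Birman--Krein formula \cite[Ch.~8]{Ya}, $\sigma(z)$ is the quotient of the two radial boundary values at $z$ of
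\[
\det\big[(\cU_v-\zeta)(\cU-\zeta)^{-1}\big]=-\la v,(\cU+\zeta)(\cU-\zeta)^{-1}v\ra .
\]
These values have real parts $\pm\|v(z)\|^2$. Hence $\sigma(z)\ne1$ for almost every $z$ with $v(z)\ne0$. Since $P_+P_-=0$, the equality $\fc(\cU_v)=\fm$ implies
\[
P_+(z)v(z)\otimes P_-(z)v(z)=0\qquad\text{almost everywhere.}
\]
The left side is a complex quadratic function of $v$, continuous from $\cK$ to $L^1$. If it vanished on the given set, it would vanish on $\cK_\R$ and hence on $\cK$. This is impossible, since both ranks are positive.
\end{proof}

\section{Slow transport}\label{sec:tr}
\begin{prop}\label{transport}
If $\omega$ is Diophantine and $\fm(V,\omega)=0$, the Fourier coefficients of $U_t(\theta)$ satisfy
\begin{equation}\label{T}
\|\hat U_t(\ell)\|\le C_p\la t\ra^3\la\ell\ra^{-p}\qquad\text{for all }p,\ t\in\R,\ \ell\in\Z^2 .
\end{equation}
\end{prop}

The point is that the power of $t$ does not depend on $p$. We need the following inequality, proved in Appendix \ref{app}.

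\begin{lem}\label{jensen}
Let $M=M_0+Y$ be a $d\times d$ matrix with $\|M_0\|\le1$, and let $r\ge1$. Then, with an absolute constant $C$,
\[
\int\log^+\|(M-rz)^{-1}\|\,dz\le\|Y\|_1+C\log 2d .
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{transport}]
The claim does not depend on the gauge. We use the one of Lemma \ref{smooth}, in which $A-A_0$ is smoothing together with all its derivatives. Fix $B$ such that the integral in \eqref{dual} is less than $1/100$.

\smallskip\noindent\textbf{Step I: a weighted estimate in a box.}
Let $b$ be a large multiple of $6$, and put $L=b^3$ and $y=\pm1/b$. Define $A^b$ by keeping in $A-A_0$ only the Fourier modes $|m|\le b$ and the entries $j,k\le b$. Then $\cU^b=SA^b$ satisfies $\|\cU-\cU^b\|=O(b^{-\infty})$. Also
\[
e^{yn}\cU^be^{-yn}=SA^b(\varphi-iy),\qquad A^b(\varphi-iy)=A(1+yF)+O(y^2)\quad\text{in }\fS .
\]
By the choice of $B$,
\[
(1+yB)\,e^{yn}\cU^be^{-yn}(1+yB)^{-1}=\cU+SY(\varphi),\qquad\int\|Y\|_1\,d\varphi\le\frac{|y|}{100}+O(y^2).
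\]

Let $\Lambda$ be the projection on $\{0\le n<L,\ j\le b\}$, and put $\cU_\Lambda=\Lambda\,\cU^b\Lambda$. The compression of $Y$ to $0\le n<L$ is the average over $\varphi$ of $|\epsilon_\varphi\ra\la\epsilon_\varphi|\otimes Y(\varphi)$, where $\epsilon_\varphi=(e^{-in\varphi})_{0\le n<L}$. Hence $\|\Lambda SY\Lambda\|_1\le L\int\|Y\|_1d\varphi$. Moreover $\|[\Lambda,B]\|_1=O(1)$. So for large $b$ the matrix
\[
(1+y\Lambda B\Lambda)\,e^{yn}\cU_\Lambda e^{-yn}(1+y\Lambda B\Lambda)^{-1}
\]
differs from the contraction $\Lambda\,\cU\Lambda$ by at most $b^2/50$ in trace norm.

Let $t\ge1$ be an integer and $r=1+1/t$. Assume for now that $\|\cU-\cU^b\|\le1/(2t)$, so that $\|(\cU_\Lambda-rz)^{-1}\|\le2t$. Apply Lemma \ref{jensen} and Markov's inequality for both signs of $y$. On a set of $z$ of measure at least $1/2$ we obtain
\begin{equation}\label{barrier}
\sum_\pm\big\|e^{\pm n/b}(\cU_\Lambda-rz)^{-1}e^{\mp n/b}\big\|_{\rm HS}^2\le e^{b^2/4}.
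\end{equation}
After multiplication by $|\det(\cU_\Lambda-rz)|^2$, this is an inequality between trigonometric polynomials of degree at most $b^4$. It therefore holds on some arc of length at least $cb^{-4}$.

\smallskip\noindent\textbf{Step II: decay of the resolvent.}
Let $|\zeta|=r$, let $f$ be a unit vector supported at $n=0$, and put $\psi=(\cU-\zeta)^{-1}f$. Then $\|\psi\|\le t$. By \eqref{cov}, translating the box by $k$ rotates $z$ by $k\alpha$. Since $\omega$ is Diophantine, there is $1\le k\le b^C$ such that \eqref{barrier} holds at $\zeta$ for the translated box, which we still call $\Lambda$. Now
\[
(\cU_\Lambda-\zeta)\Lambda\psi=-\Lambda\,\cU^b(1-\Lambda)\psi+\Lambda(\cU^b-\cU)\psi .
\]
The first term on the right is supported within distance $b$ of the two ends of the box. We apply \eqref{barrier} to it, and the bound $2t$ to the second term. On the middle third of the box, the norm of $\Lambda\psi$ is then at most
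\[
Ct\,e^{b^2/8-b^2/3}+2t^2\|\cU-\cU^b\|=t^2O(b^{-\infty}).
\]

Take $\Pi=\Pi_{k+L/2}$. Then $(\cU-\zeta)\Pi\psi=[\cU,\Pi]\psi$, and $[\cU^b,\Pi]$ involves only the middle third of the box. Hence $\|\Pi\psi\|\le t^3O(b^{-\infty})$. If instead $\|\cU-\cU^b\|>1/(2t)$, the same bound follows from $\|\psi\|\le t$. The argument to the left of $0$ is identical. Since $b$ is arbitrary,
\[
\|\one_{|n|\ge m}(\cU-\zeta)^{-1}\one_{n=0}\|\le C_p\,t^3m^{-p}\qquad\text{for all }m,t\geq1 .
\]

\noindent\textbf{Step III: the propagator.}
Cauchy's formula on $|\zeta|=1+1/t$ gives the same bound for $\cU^t=S^tU_{tT}(0,\varphi)$. By the composition law,
\[
\|\partial_{\theta_2}^pU_t(\theta)\|\le C_p\la t\ra^3\qquad\text{for all }t\in\R,\ \theta\in\T^2 .
\]
For the derivatives along the flow, write $U_t=e^{-itD}+Z_t$. The two Duhamel formulas give $\|H_0^aZ_t\|+\|Z_tH_0^a\|\le C_a|t|$ for all $a$. Hence also $\|H_0^aZ_tH_0^{a}\|\le C_a'|t|$. The composition law gives
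\[
i\omega\cdot\partial_\theta Z_t=(D+R(\theta+\omega t))Z_t-Z_t(D+R(\theta))+R(\theta+\omega t)e^{-itD}-e^{-itD}R(\theta).
\]
By induction, $\|(\omega\cdot\partial_\theta)^pU_t\|\le C_p\la t\ra$. Since $|\ell|\le C(|\ell_2|+|\omega\cdot\ell|)$, estimate \eqref{T} follows.
\end{proof}

\section{Melnikov conditions and reducibility}\label{sec:red}
Here we prove Theorem \ref{thm2}(ii). Reducibility clearly implies $\fm=0$, so only the converse needs proof.

\subsection{Melnikov conditions}
Fix $V$. Let $\one_\ell$ and $\one_{\le L}$ be the projections on the Fourier mode $\ell\in\Z^2$ and on the modes $|\ell|\le L$. Let $K_L$ be the compression of $K$ to $|\ell|\le3L$. It is bounded below and has compact resolvent. By the min-max principle, its eigenvalues $\sigma_1^L\le\sigma_2^L\le\cdots$ are $3L$-Lipschitz in $\omega$. For large $L$, fewer than $L^5$ of them are at most $2L^5$.

\begin{lem}
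For almost every $\omega$ and all large $L$,
\begin{equation}\label{mel}
|\omega\cdot\ell+\sigma_a^L-\sigma_{a'}^L|\ge2L^{-20}\qquad\text{for }7L\le|\ell|\le14L,\quad a,a'\le L^5 .
\end{equation}
\end{lem}
\begin{proof}
The function inside the absolute value increases at rate at least $L$ in the direction of $\ell$. In a bounded set of frequencies, \eqref{mel} therefore fails on a set of measure $O(L^{-9})$. The Borel--Cantelli lemma applies.
\end{proof}

From now on $\omega$ is Diophantine, satisfies \eqref{mel} for large $L$, and $\fm(V,\omega)=0$. Let $E(\cdot)$ be the spectral measure of $K$.

\subsection{Pure point spectrum}
\begin{lem}\label{far}
Let $\Sigma\subset[-2L^5,2L^5]$ be a Borel set with $\dist(\Sigma,\spec K_L)\ge L^{-20}$. Then $\|E(\Sigma)\one_{\le L}\|=O(L^{-\infty})$, uniformly in $\Sigma$.
\end{lem}
\begin{proof}
Let $\sigma\in\Sigma$ and $\eta=L^{-21}$, and let $g\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. For a unit vector $f$ put
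\[
u_p=g_p\big((K-\sigma)/\eta\big)\one_{\le L}f,\qquad g_p(u)=u^pg(u).
\]
Then $\|u_p\|\le C_p$. Fourier inversion and \eqref{T} give $(1-\one_{\le3L})u_p=O(L^{-\infty})$. Since $V$ is bounded,
\[
(K_L-\sigma)\one_{\le3L}u_p=\eta\one_{\le3L}u_{p+1}+O(L^{-\infty}).
\]
So $\|u_p\|\le L^{-1}\|u_{p+1}\|+O(L^{-\infty})$, and by iteration $u_0=O(L^{-\infty})$. Finally, $\Sigma$ is covered by $O(L^{26})$ intervals $[\sigma-\eta,\sigma+\eta]$ with $\sigma\in\Sigma$.
\end{proof}

Put
\[
S_L=\{\sigma:\ |\sigma|\le L^5,\ \dist(\sigma,\spec K_L)\le L^{-20}\},\qquad \Sigma_L=\bigcap_{L'\ge L}S_{L'} .
\]
Summing the estimates of Lemma \ref{far} over $L'\ge L$ gives
\begin{equation}\label{exh}
\|E([-L^5,L^5]\setminus\Sigma_L)\one_{\le L}\|=O(L^{-\infty}).
\end{equation}
Let $|\ell|\ge7L$ and $L'=\lfloor|\ell|/7\rfloor$. Since $e^{-i\ell\cdot\theta}Ke^{i\ell\cdot\theta}=K+\omega\cdot\ell$, we have $\|\one_\ell E(S_{L'})\|=\|\one_0E(S_{L'}-\omega\cdot\ell)\|$. By \eqref{mel}, Lemma \ref{far} applies to the translated set. Therefore, uniformly for large $L$,
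\begin{equation}\label{loc}
\|\one_\ell E(\Sigma_L)\|\le C_p|\ell|^{-p}\qquad\text{for }|\ell|\ge7L .
\end{equation}

Each $\one_\ell E(\Sigma_L)$ is compact, because $H_0\one_\ell E(\Sigma_L)$ is bounded. By \eqref{loc} the projection $E(\Sigma_L)$ is compact, so it has finite rank. By \eqref{exh} it tends strongly to $1$. Hence $K$ has pure point spectrum, and every eigenvalue lies in some $\Sigma_L$. By \eqref{loc} and the eigenvalue equation, all eigenfunctions belong to $C^\infty(\T^2;\cH^r)$ for every $r$.

\subsection{The reducing transformation}
We pass to the gauge of Lemma \ref{smooth}. Let $j$ be large and $L=\lfloor\sqrt j\rfloor$. We have $(K-\mu_j)e_j=O(j^{-\infty})$, and $\cT_0e_j$ is smooth in $\theta$ uniformly in $j$. By \eqref{exh}, the projection $E(\Sigma_L\cap[\mu_j-j^{-\tau},\mu_j+j^{-\tau}])$ is not zero. Let $\Psi_j$ be a normalized eigenfunction in its range, with eigenvalue $\lambda_j$. By \eqref{loc} and the smoothness of $\cT_0$,
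\[
\|\hat\Psi_j(\ell)\|\le C_p|\ell|^{-p}\qquad\text{for }|\ell|\ge14L .
\]

The eigenvalue equation reads
\[
(\omega\cdot\ell+\mu_k-\lambda_j)\la e_k,\hat\Psi_j(\ell)\ra=-\la e_k,\widehat{R\Psi_j}(\ell)\ra .
\]
For $|\ell|\le14L$ and $k\ne j$, the divisor has modulus at least $j$. Since $Re_j=O(j^{-\infty})$, the part $\Psi_j^\perp$ of $\Psi_j$ orthogonal to $e_j$ satisfies $\|\Psi_j^\perp\|\le Cj^{-1}\|\Psi_j^\perp\|+O(j^{-\infty})$. For $k=j$ and $0<|\ell|\le14L$, the divisor has modulus at least $j^{-\tau}$, and the right side is $O(j^{-\infty})$.

After a change of phase we conclude that $\Psi_j=e_j+O(j^{-\infty})$ in $L^2$. Every Sobolev norm of $\Psi_j$ is bounded by a power of $j$, by the Fourier decay and the equation. By interpolation, $\Psi_j=e_j+O(j^{-\infty})$ in every space $C^p(\T^2;\cH^r)$.

For $J$ large, define $\cT_1(\theta)e_j=\Psi_j(\theta)$ for $j>J$. This map differs from the inclusion by an element of $\cA^{-\infty}$ of small operator norm, and
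\[
U_t(\theta)\cT_1(\theta)=\cT_1(\theta+\omega t)e^{-it\diag(\lambda_j)}.
\]
Since $U_t$ is unitary, the isometry $\cT_2=\cT_1(\cT_1^*\cT_1)^{-1/2}$ has the same two properties. Its range has codimension $J$ for every $\theta$.

The functions that are pointwise orthogonal to this range form a subspace of $L^2(\T^2;\cH)$. It reduces $K$ and is invariant under multiplication by $e^{i\ell\cdot\theta}$. In this subspace choose one eigenvalue in each class modulo $\omega\cdot\Z^2$, and an orthonormal basis of each chosen eigenspace. The pointwise scalar product of two such functions is an eigenfunction of $\omega\cdot\partial_\theta$, or zero. So these functions are orthonormal at every $\theta$. Their products with the $e^{i\ell\cdot\theta}$ form a basis of the subspace, so there are exactly $J$ of them.

Adding them to $\cT_2$ as the first $J$ columns gives a unitary $\cT_3\in1+\cA^{-\infty}$. Then $\cT=\cT_0\cT_3$ satisfies \eqref{floq}. This proves Theorem \ref{thm2}(ii). \qed

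\section{Generic absence of absolutely continuous spectrum}\label{sec:gen}
In this section $A$ and $\cU$ refer to the potential $V$, in the gauge $\cT_0$ of Lemma \ref{smooth}. With $U_t$ the original propagator, put
\[
\theta(t)=(\omega_1t,\varphi+\omega_2t),\qquad \tilde U_t(\varphi)=U_t(0,\varphi)\cT_0(0,\varphi).
\]
Let $\chi(\varphi,x)$ be a real trigonometric polynomial, odd in $x$, of norm one in $\cK$. Define
\begin{equation}\label{v}
v(\varphi)=\tilde U_{T/2}(\varphi)^*\chi(\varphi+\alpha/2).
\end{equation}
The map $\chi\mapsto v$ is the restriction of a unitary operator on $\cK$.

\begin{prop}\label{key}
Fix $V\in\cV_0$, $\chi$ as above, $T_0>0$, $\tau\geq1$ and $k\ge8$. There are random potentials $V_N\in\cV_0$, independent of $\omega$ and with $\sup\|V_N-V\|_{C^k}\to0$, such that
\[
\limsup_{N\to\infty}\E\,\fm(V_N,\omega)\le\fm(V,\omega)-\frac1{4\pi}\big(\fm(V,\omega)-\fc(\cU_v)\big)
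\]
for every Diophantine $\omega$ with exponent $\tau$ and $T\in[T_0,2T_0]$.
\end{prop}

\subsection{The perturbation}
Put
\[
\delta_0=N^{-k-20},\quad\delta_*=\delta_0N^{-1/2},\quad d=\lceil\delta_*^{-\tau-2}\rceil,\quad h=\frac{\pi}{T_0N^2},\quad s=N^{-k'} .
\]
Below, $N^C$ denotes powers whose exponent depends only on $k$ and $\tau$. We take $k'$ so large that each of the finitely many quantities $sN^C$ that occur is $O(\delta_0^2)$.

Let $G(u)=\sum c_me^{imu}$ be a smooth, real, even function on $\T$, equal to $1$ for $|u|\le1/4$ and supported in $|u|\le1/2$. Let $\vartheta\ge0$ be a non-zero smooth function on $\T$ supported in $(5\pi/4,3\pi/2)$. Let $\eta\geq0$ be a smooth bump at $0$, of Lebesgue integral one, rescaled to width $\delta_0/(Nd)$. Define
\begin{gather*}
V_N=V+\delta\,\vartheta(\theta_1)\cos2Nx+sW,\\
W=2\pi\,e_N(x)\chi(\theta_2,x)\sum_{|m|\le N}c_m\,\eta(\theta_1-\pi-mh)\cos(l\theta_2+m\xi).
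\end{gather*}
The parameters $l,\xi,\delta$ are independent random variables:
\begin{itemize}
\item $l$ is uniform in $\{1,\dots,d\}$ and $\xi$ is uniform in $\T$;
\item the law of $\delta\in[-\delta_0,\delta_0]$ is the harmonic measure at $-i\delta_*$ of the lower half-disc of radius $\delta_0$, conditioned on the diameter.
\end{itemize}
The diameter has harmonic measure $1-o(1)$. For large $N$ we have $V_N\in\cV_0$, and $V_N\to V$ in $C^k$ uniformly in the parameters. The term with $\delta$ shifts the energy of the mode $e_N$. The train of kicks $W$ couples this mode to the low ones.

Now fix $\omega$. Put
\[
\varsigma=s/\omega_1,\qquad \zeta=N^2h/\omega_1\in[1/2,1],\qquad \xi'=\xi+lh\omega_2/\omega_1 .
\]
Call $(l,\xi)$ \emph{good} if $|\xi'-\zeta|<1/4$ modulo $2\pi$. This event has probability $1/4\pi$ and is independent of $(l,\delta)$. Let $\E'$ be the expectation conditioned on it.

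By semicontinuity and integrality, $\fm(V_N,\omega)\le\fm(V,\omega)$ for large $N$ and all values of the parameters. So it suffices to prove
\begin{equation}\label{goal}
\limsup_{N\to\infty}\E'\fm(V_N,\omega)\le\fc(\cU_v).
\end{equation}

\subsection{The perturbed return operator}
Let $\cU'=SA'$ be the return operator of $V_N$ in the gauge $\cT_0$ of $V$. Put $q=1-|e_N\ra\la e_N|$, and let $Q$ be the corresponding projection of $\cK$. We identify $(1-Q)\cK$ with $L^2(\T)$.

We allow complex $|\delta|\le2\delta_0$. The symbol $\fe$ denotes any quantity that is holomorphic in $\delta$ and has norm $O(\delta_0/N)$, uniformly in $\delta$, in $\varphi$ and in good $(l,\xi)$. We call \emph{deterministic} what does not depend on $l,\xi,\delta$.

\begin{lem}\label{block}
Let $(l,\xi)$ be good. There is an operator $\Gamma$, equal to $1$ on $Q\cK$ and to multiplication by a smooth nowhere vanishing function on $(1-Q)\cK$, such that
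\[
\Gamma^{-1}\cU'\Gamma=\begin{pmatrix}\sA&\sB\\ \sC&aS\end{pmatrix},\qquad
\begin{aligned}
\sA&=Q\,\cU Q+\fe,&\sB&=-i\varsigma S(qAv_N+\fe),\\
\sC&=-i\varsigma aS(v_N^*q+\fe),\quad& a&=e^{-iT\mu_N+il\alpha+ic\delta}(1+\fe).
\end{aligned}
\]
Here $a$ does not depend on $\varphi$, and $c=\frac12\int_0^T\vartheta(\omega_1t)\,dt>0$. The functions $v_N(\varphi)\in\cH$ are deterministic and converge uniformly to $v$. Moreover:
\begin{itemize}
\item[(i)] The functions of $\varphi$ defining $\sB$ and $\sC$ have $C^{\lceil\tau\rceil+3}$ norm $O(N^C)$.
\item[(ii)] For real $\delta$ one has $|a|=1-\varsigma^2\big(\frac12\|v_N\|_\cK^2+O(\delta_0/N)\big)$ and $\|\Gamma^*\Gamma-1\|=O(s^2N^C)$.
\item[(iii)] $A'$ is admissible for real $\delta$. For every $m$ one has $[\Pi_m,\cU'-\cU]=\delta Y_1+Y_2$, where $Y_1$ is deterministic with $\|Y_1\|_1=O(N^8)$, and $Y_2$ is holomorphic in $\delta$ with $\|Y_2\|_1=O(\delta_0/N)$.
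\end{itemize}
\end{lem}

\begin{proof}
The two perturbations act at different times. Hence $A'=AM_\delta M_s$, where $M_\delta$ and $M_s$ are the propagators over $[0,T]$ of $\delta\vartheta\,\tilde U_t^*\cos(2Nx)\tilde U_t$ and of $s\,\tilde U_t^*W\tilde U_t$. By Lemma \ref{smooth},
\begin{equation}\label{mode}
\tilde U_te_N=e^{-i\mu_Nt}\cT_0(\theta(t))e_N+O(N^{-\infty}).
\end{equation}

\smallskip\noindent\textbf{Step I: the energy shift.}
The only non-zero diagonal entry of $\cos2Nx$ is $-1/2$, at $j=N$. Its other non-zero entries join modes with $|j^2-j'^2|\ge4N$. So
\[
\cos2Nx=-\tfrac12(1-q)+[H_0,X_N],\qquad\|X_N\|=O(1/N).
\]
We have $\partial_t(\tilde U_t^*X_N\tilde U_t)=i\tilde U_t^*[H_0+V,X_N]\tilde U_t$. An integration by parts in the first Dyson term, together with \eqref{mode}, gives
\begin{equation}\label{Md}
M_\delta=q+e^{ic\delta}(1-q)+\fe .
\end{equation}
The same error bound holds for each $\varphi$-derivative.

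We claim that the off-diagonal blocks of $M_\delta$ are $O(N^{-\infty})$. This is an adiabatic theorem, as in \cite{Ne}. In the gauge $\cT_0$, the Hamiltonian with $s=0$ is $D+B(\theta)$, where $B$ is bounded in $C^\infty(\T^2;\cL(\cH))$ uniformly in $N$. The line spanned by $e_N+u(\theta)$, with $u=qu$, is invariant if
\[
(D-\mu_N)u=i\omega\cdot\partial_\theta u-qB(e_N+u)+\la e_N,B(e_N+u)\ra u .
\]
Since $\|(D-\mu_N)^{-1}q\|=O(1/N)$, iterating this equation $p$ times from $u=0$ solves it up to $O(N^{-p})$. The iterates depend locally on $B$. Near $\theta_1=0$ we have $B=R$, so there they are $O(N^{-\infty})$. Duhamel's formula now gives $qM_\delta e_N=O(N^{-\infty})$. The same then holds for $M_\delta^{-1}$, and $M_\delta^*=M_{\bar\delta}^{-1}$ gives the other block.

\smallskip\noindent\textbf{Step II: the kicks.}
We have $M_s=1-i\varsigma Y+O(s^2N^C)$, with the self-adjoint operator $Y=\omega_1\int_0^T\tilde U_t^*W\tilde U_t\,dt$. We compute $Ye_N$.

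Since $\cT_0\in1+\cA^{-1}$ and $\pi e_N^2=1-\cos2Nx$, we can write
\[
\pi\,e_N\,\chi\cdot\cT_0e_N=y_0+y_2,\qquad y_2=y_+e^{2iNx}+y_-e^{-2iNx}.
\]
Here $y_0,y_\pm$ are bounded in $C^\infty(\T^3)$, the functions $y_0,y_2$ are odd in $x$, and $y_0\to\chi$. Put
\[
g_0(t)=e^{-i(\mu_N-N^2)t}\tilde U_t^*y_0(\theta(t)),\qquad g_2(t)=e^{-i(\mu_N+3N^2)t}\tilde U_t^*y_2(\theta(t)).
\]
We have $\partial_t[\tilde U_t^*y(\theta(t))]=i\tilde U_t^*(Ky)(\theta(t))$ and $(K-4N^2)^py_2=O(N^p)$. So the $p$-th derivatives of $g_0$ and $g_2$ are $O(N^p)$.

Replacing $\eta$ by a Dirac mass changes $Ye_N$ by $O(\delta_0/N)$. With $t_m=T/2+mh/\omega_1$, formula \eqref{mode} gives
\[
Ye_N=\sum_\pm e^{\pm il(\varphi+\alpha/2)}\sum_{|m|\le N}c_m\Big[e^{-iN^2T/2}e^{im(\pm\xi'-\zeta)}g_0(t_m)+e^{3iN^2T/2}e^{im(\pm\xi'+3\zeta)}g_2(t_m)\Big]+\fe .
\]
Since $h=O(N^{-2})$, Taylor's formula gives, for $g=g_0,g_2$ and every $p$,
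\[
\sum_{|m|\le N}c_me^{imu}g(t_m)=\sum_{p'<p}\frac{(-ih/\omega_1)^{p'}}{p'!}\,G^{(p')}(u)\,g^{(p')}(T/2)+O(N^{-p}).
\]
For good $(l,\xi)$, we have $G=1$ near $\xi'-\zeta$. The other three arguments lie within $1/4$ of $-2\zeta$, $4\zeta$ and $2\zeta$, and $G$ vanishes near them. Therefore
\begin{equation}\label{Ye}
Ye_N=e^{i\beta+il\varphi}v_N+\fe,\qquad v_N:=\tilde U_{T/2}^*\,y_0(\theta(T/2)),
\end{equation}
with a real constant $\beta$. The functions $v_N$ are bounded in every $\cH^r$, and they tend to $v$.

\smallskip\noindent\textbf{Step III: the scalar block.}
By \eqref{Md},
\[
\la e_N,A'e_N\ra=e^{-iT\mu_N+ic\delta+r(\varphi)},\qquad r=O(\delta_0/N)\ \text{ in }C^{2\lceil\tau\rceil+6}.
\]
Solve $g(\varphi+\alpha)-g(\varphi)=r(\varphi)-\int r$, with $\int g=0$. Let $\Gamma$ be multiplication by $e^{-i\beta-il\varphi+g}$ on $(1-Q)\cK$. The block form and (i) now follow from Step I and \eqref{Ye}.

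For real $\delta$, unitarity gives $\re r=\frac12\log(1-\|qA'e_N\|^2)$. Since $\|qA'e_N\|=\varsigma(\|v_N(\varphi)\|+O(\delta_0/N))$, this gives the formula for $|a|$. It also gives $\re g=O(s^2N^C)$, which proves (ii).

For (iii), apply Lemma \ref{magnus} with $t_*=T/8$. The difference $V_N-V$ is supported in $\pi/2<\theta_1<3\pi/2$. So the gauges $e^{iX}$ of $V_N$ and of $V$ coincide on $\{\theta_1=0\}$. By Lemma \ref{magnus}(iii) and the Dyson series, $A'-A$ is smooth with values in $\fS$. As an element of $C^3(\T;\fS)$, it is a bounded holomorphic function of $V_N-V$ in the unit ball of $C^8$. Its Taylor expansion is $\delta$ times a deterministic term of size $O(N^8)$, plus $O(\delta_0^2N^{16}+sN^C)$. We conclude as in \eqref{comm}.
\end{proof}

\subsection{Spectral averaging}
Put $\kappa=\frac12\|v_N\|_\cK^2+1/N$ and $w=a(1+\varsigma^2\kappa)$. For real $\delta$, Lemma \ref{block}(ii) gives
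\[
\varepsilon:=|w|^2-1=(2+o(1))\,\varsigma^2/N .
\]
We localize the spectrum of $\cU'$ near $w$ by the Poisson kernel
\[
\cP=\varepsilon\,|w-\cU'|^{-2}=\re\big[(w+\cU')(w-\cU')^{-1}\big].
\]

\begin{lem}\label{weg}
For every good $(l,\xi)$, the average of $Q\cP Q$ over $\delta$ is at most $C/\delta_*$. Moreover $\E'\,Q\cP Q\le1+o(1)$.
\end{lem}
\begin{proof}
Put
\[
Z(\delta)=w^{-1}\big(\sA+\sB(w-aS)^{-1}\sC\big),\qquad \Xi(Z)=\re\big[(1+Z)(1-Z)^{-1}\big].
\]
Note that $\Xi(Z)\ge0$ when $\|Z\|<1$. For real $\delta$, Schur's formula gives $Q\cP Q=\Xi(Z(\delta))$. For $f\in Q\cK$ and $u=\Gamma(w-aS)^{-1}\sC f$ we have $\cU'(f+u)=w(Zf+u)$. Unitarity then gives $\|Z(\delta)\|\le|w|^{-1}<1$ for real $\delta$.

Since $\|\varsigma^2(1+\varsigma^2\kappa-S)^{-1}\|\le1/\kappa$, Lemma \ref{block} shows that
\[
Z(\delta)=e^{-il\alpha-ic\delta}(Z_N+\fe),\qquad Z_N\text{ deterministic}.
\]
In particular $\|Z_N\|\le1+O(\delta_0/N)$. Cauchy's estimate gives $\partial_\delta\fe=O(1/N)$ for $|\delta|\le\delta_0$. So, on the closed lower half-disc,
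\[
\|Z(\delta_1-i\delta_2)\|\le e^{-c\delta_2}\big(\|Z(\delta_1)\|+C\delta_2/N\big)<1 .
\]
Thus $\Xi(Z(\delta))$ is a positive harmonic function there. By the choice of the law of $\delta$, its average is at most $(1+o(1))\,\Xi(Z(-i\delta_*))$.

Put $Z_*=e^{-c\delta_*}Z_N$. Then
\[
\|Z_*\|\le1-c\delta_*/2,\qquad \|Z(-i\delta_*)-e^{-il\alpha}Z_*\|=O(\delta_*N^{-1/2}).
\]
This proves the first claim. The operators $e^{-il\alpha}Z_*+\lambda(Z(-i\delta_*)-e^{-il\alpha}Z_*)$ are strict contractions for complex $|\lambda|\le c'N^{1/2}$. Harnack's inequality in $\lambda$ therefore gives
\[
\Xi(Z(-i\delta_*))\le(1+o(1))\,\Xi(e^{-il\alpha}Z_*).
\]
Finally, $|\E'e^{-iml\alpha}|\le Cm^\tau/d$ for $m\geq1$. Hence
\[
\E'\,\Xi(e^{-il\alpha}Z_*)=1+2\re\sum_{m\ge1}\E'(e^{-iml\alpha})Z_*^m=1+O(d^{-1}\delta_*^{-\tau-1})=1+o(1).\qedhere
\]
\end{proof}

\subsection{The limiting impurity}
We now prove \eqref{goal}. For a random vector $f$ put $\sn f^2=\E'\la f,\cP f\ra$. This seminorm is invariant under $\cU'$ and has the following properties.
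\begin{itemize}
\item[(a)] $\sn f\le(1+o(1))\|f\|$ if $f\in Q\cK$ is deterministic.
\item[(b)] $\sn f\le C\delta_*^{-1/2}\sup\|f\|$ if $f\in Q\cK$ is holomorphic or antiholomorphic in $|\delta|\le2\delta_0$. In particular, errors $\fe$ with values in $Q\cK$ have seminorm $o(1)$.
\item[(c)] $\sn{(\cU'-w)f}\le\varepsilon^{1/2}\sup\|f\|$ and $\sn f\le C\varepsilon^{-1/2}\sup\|f\|$ for every $f$.
\end{itemize}
Property (c) follows from the definition of $\cP$. Properties (a) and (b) follow from Lemma \ref{weg}; for (b), expand $f$ in a power series.

Let $P'=P_+-P_-$ be the operator associated with $\cU'$ in Section \ref{sec:ac}, and put $\rho'=P'\cP$. The Poisson kernel has integral one, so \eqref{flux} gives
\begin{equation}\label{m'}
\fm(V_N,\omega)=\tr\big(\rho'\,\cU'^*[\Pi_m,\cU']\big)\qquad\text{for every }m .
\end{equation}
Also $|\E'\la f,\rho'g\ra|\le\sn f\sn g$. By (a), the self-adjoint operators $\E'Q\rho'Q$ have norm at most $1+o(1)$. Pass to a subsequence that realizes the $\limsup$ in \eqref{goal} and along which they converge weakly. The limit $\rho$ is a self-adjoint contraction.

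\smallskip\noindent\textbf{Step I: $\rho$ commutes with $\cU_v$.}
Let $f_n=e^{in\varphi}e_N$ and $u_n=\Gamma f_n$. By Lemma \ref{block},
\[
(w-ae^{-in\alpha})u_n=\sB f_n-(\cU'-w)u_n .
\]
By (a)--(c), the two terms on the right have seminorms $O(\varsigma)$ and $o(\varsigma)$. We have $w-a=a\varsigma^2\kappa$ with $\kappa\to1/2$, and $|w-ae^{-in\alpha}|\ge c'|n|^{-\tau}$ for $n\neq0$. Hence
\begin{equation}\label{un}
\sn{\varsigma a\,u_0+2iQ\,\cU v}\to0,\qquad\sn{u_n}\le C\varsigma|n|^\tau\quad(n\ne0).
\end{equation}

Let $f$ be a fixed trigonometric polynomial in $(\varphi,x)$, so that $Qf=f$ for large $N$. Then
\[
\cU'f=\sA f+\sum_n\la f_n,\sC f\ra u_n .
\]
By Lemma \ref{block}(i) and \eqref{un}, the terms with $n\neq0$ have total seminorm $O(sN^C)$. Moreover $\la f_0,\sC f\ra=-i\varsigma a(\la v,f\ra+o(1))$. Using \eqref{un} again, we get
\begin{equation}\label{inter}
\sn{\cU'Qf-Q\,\cU_vf}\to0 .
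\end{equation}
By (a) this extends to every $f\in\cK$. Since $\rho'$ commutes with $\cU'$, it follows that $\la\cU_vf,\rho\,\cU_vg\ra=\la f,\rho g\ra$ for all $f,g$.

\smallskip\noindent\textbf{Step II: the current of $\rho$.}
Fix $m\ge1$. The operator $\Gamma\Pi_m\Gamma^{-1}-\Pi_m$ is trace class, and $\rho'$ commutes with $\cU'$. So we may replace $\Pi_m$ by $\Gamma\Pi_m\Gamma^{-1}$ in \eqref{m'}. The block $aS$ commutes with $\Pi_m$. With $\tilde u_n=(\Gamma^*)^{-1}f_n$ we obtain
\begin{equation}\label{three}
\begin{aligned}
\fm(V_N,\omega)={}&\tr\big(\rho'\cU'^*Q[\Pi_m,\cU']Q\big)\\
&+\sum_n\la\tilde u_n,\rho'\cU'^*[\Pi_m,\sB]f_n\ra+\sum_n\la[\Pi_m,\sC]^*f_n,\rho'\cU'^*u_n\ra .
\end{aligned}
\end{equation}

In the first term use Lemma \ref{block}(iii), and expand trace class operators in singular vectors. By (a), $\delta Y_1$ contributes $O(\delta_0N^8)$ in expectation. By the argument for (b), $Y_2$ contributes $O(\delta_0/(N\delta_*))$. Both tend to zero. By (a) and \eqref{inter}, the expectation of the first term therefore tends to $\tr(\rho\,\cU_v^*[\Pi_m,\cU])$.

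We turn to the two sums. By Lemma \ref{block}(ii) and (c), $\sn{\tilde u_n-u_n}=O(sN^C)$. By Lemma \ref{block}(i) and (b), the vectors $[\Pi_m,\sB]f_n$ and $[\Pi_m,\sC]^*f_n$ have seminorm $O(N^C\la n-m\ra^{-\tau-2})$. So, by \eqref{un}, the terms with $n\ne0$ contribute $O(sN^C)$ in expectation. For $n=0$ we have $\sn{u_0}=O(1/\varsigma)$ and
\[
\sn{[\Pi_m,\sB]f_0}+\sn{[\Pi_m,\sC]^*f_0}\le C\varsigma\big(\|\Pi_m\cU v\|+\|\Pi_mv\|+o(1)\big).
\]
The trace norm of $[\Pi_m,\cU_v-\cU]$ is also at most $C(\|\Pi_m\cU v\|+\|\Pi_mv\|)$. Altogether, with $C$ independent of $m$,
\[
\Big|\lim_N\E'\fm(V_N,\omega)-\tr\big(\rho\,\cU_v^*[\Pi_m,\cU_v]\big)\Big|\le C\big(\|\Pi_m\cU v\|+\|\Pi_mv\|\big).
\]
By Step I the trace is at most $\fc(\cU_v)$. Letting $m\to\infty$ proves \eqref{goal}, and hence Proposition \ref{key}. \qed

\subsection{End of the proofs}
Fix a countable set $\mathcal X$ of functions $\chi$ as above, dense in the unit sphere of the real valued functions of $\cK$. By Lemma \ref{reflect} and \eqref{v}, whenever $\fm(V,\omega)>0$ there is $\chi\in\mathcal X$ with $\fc(\cU_v)<\fm(V,\omega)$.

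\begin{proof}[Proof of Theorem \ref{thm2}(iii)]
Openness follows from part (i). If $\fm(V,\omega)>0$, then for any $k\ge8$ Proposition \ref{key} gives a potential $V'$, arbitrarily close to $V$ in $C^k$, with $\fm(V',\omega)<\fm(V,\omega)$. After finitely many such steps the multiplicity is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Omega$ be a compact set of frequencies on which $T\in[T_0,2T_0]$, and put
\[
\Phi(V)=\int_\Omega\fm(V,\omega)\,d\omega .
\]
By Theorem \ref{thm2}(i) and Fatou's lemma, $\Phi$ is finite and upper semicontinuous on $\cV_0$. Its points of continuity therefore form a dense $G_\delta$ set. Let $V$ be one of them, and suppose that $\Phi(V)>0$.

Almost every $\omega$ is Diophantine with exponent $2$. Since $\mathcal X$ is countable, there are $\chi\in\mathcal X$ and $\epsilon>0$ such that $\fc(\cU_v)\le\fm(V,\omega)-\epsilon$ on a set of such $\omega\in\Omega$ of outer measure at least $\epsilon$. For every $k\ge8$, Proposition \ref{key}, Fubini's theorem and Fatou's lemma give
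\[
\limsup_{N\to\infty}\E\,\Phi(V_N)\le\Phi(V)-\frac{\epsilon^2}{4\pi}.
\]
The number $\epsilon$ does not depend on $k$. This contradicts the continuity of $\Phi$ at $V$. Hence $\Phi(V)=0$.

Countably many sets $\Omega$, together with their reflections, cover $\R^2$ up to a null set. So for $V$ in a dense $G_\delta$ set we have $\fm(V,\omega)=0$ for almost every $\omega$. Theorem \ref{thm2}(ii) completes the proof.
\end{proof}

\subsection{A final remark}
We have not proved that Theorem \ref{thm1} holds for every potential. By Theorem \ref{thm2}, this is equivalent to the absence of absolutely continuous spectrum for every $V$ and almost every $\omega$.

The restriction to two frequencies is essential to our method, since it makes the wire one-dimensional. With four or more frequencies the wire is replaced by a lattice of dimension at least three. The Anderson transition found numerically for the quasi-periodically kicked rotor \cite{CGS} suggests that Theorem \ref{thm1} may then be false.

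\appendix
\section{Technical results}\label{app}
\subsection{Proof of Lemma \ref{smooth}}
For self-adjoint $X\in\cA^{-1}$ put
\[
\mathcal N(X)=e^{iX}Ke^{-iX}-K_0=e^{iX}Ve^{-iX}+\int_0^1e^{isX}\,i[X,K_0]\,e^{-isX}\,ds\in\cA^0 .
\]
If $Y\in\cA^{-m-1}$ with $m\geq0$, this formula shows that
\[
\mathcal N(X+Y)-\mathcal N(X)-i[Y,H_0]\in\cA^{-m-1}.
\]
Suppose that the off-diagonal part of $\mathcal N(X)$ is in $\cA^{-m}$. Define $Y_{jk}=\mathcal N(X)_{jk}/(i(j^2-k^2))$ for $j\neq k$, and $Y_{jj}=0$. Then $Y$ is self-adjoint and belongs to $\cA^{-m-1}$. The off-diagonal part of $\mathcal N(X+Y)$ is in $\cA^{-m-1}$.

Starting from $X=0$ we obtain a sequence $Y_m\in\cA^{-m-1}$. Restrict $Y_m$ to the entries $j,k\ge J_m$, with $J_m$ growing fast enough, and let $X$ be the sum of these restrictions. Then $X-\sum_{m<p}Y_m\in\cA^{-p-1}$ for every $p$. So $\mathcal N(X)$ equals a real diagonal matrix $Z(\theta)$ modulo $\cA^{-\infty}$. Since the diagonal of $V$ is in $\cA^{-\infty}$, we have $Z\in\cA^{-1}$.

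As $\omega$ is Diophantine, the equation $\omega\cdot\partial_\theta Y=Z-\int Z\,d\theta$ has a real diagonal solution $Y\in\cA^{-1}$. Take $\cT_0=e^{-iX}e^{-iY}$ and $D=H_0+\int Z\,d\theta$. \qed

\subsection{Proof of Lemma \ref{jensen}}
Replacing $M$ by $M/r$, we may assume $r=1$. Let $\lambda_i$ denote eigenvalues and $s_i$ singular values. Jensen's formula, Weyl's inequality and the bound $s_i(M)\le1+s_i(Y)$ give
\[
0\le\int\log|\det(M-z)|\,dz=\sum_i\log^+|\lambda_i(M)|\le\sum_i\log^+s_i(M)\le\|Y\|_1 .
\]
Let $f,g$ be unit vectors and $|\zeta|=1$. Then
\[
\det(M+\zeta|g\ra\la f|-z)=\det(M-z)\big(1+\zeta\la f,(M-z)^{-1}g\ra\big).
\]
Apply the upper bound to $M+\zeta|g\ra\la f|$ and the lower bound to $M$. Integrating in $\zeta$ gives
\[
\int\log^+|\la f,(M-z)^{-1}g\ra|\,dz\le\|Y\|_1+1 .
\]
For a fixed unit vector $u$, the mean of $\log|\la f,u\ra|$ over the unit sphere is at least $-C\log2d$. Applying this twice, the mean of $\log|\la f,Gg\ra|$ over $f$ and $g$ is at least $\log\|G\|-2C\log2d$, for every matrix $G$. Averaging the previous inequality over $f$ and $g$ proves the lemma. \qed

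\end{document}
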